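# Atomic ribbons in Artin groups and the K(π,1) conjecture for Tits cone intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Core double cosets of a Coxeter group factor into atoms. We prove the corresponding statement for every Artin group of finite rank, which is Godelle's ribbon conjecture. We then prove the conjecture of Garnier, Heng, Licata and Yacobi that Tits cone intersections give classifying spaces for the groups $N_A(A_J)/A_J$. In particular, every restriction of an affine Coxeter arrangement is $K(\pi,1)$. Both results rest on a new theorem: every nonempty fixed set in the Deligne complex is contractible.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $A=\langle\sigma_s:s\in S\rangle$ be its Artin group. Write $A^+$ for the positive monoid, $\bar g\in W$ for the image of $g\in A$, and $\sigma_w$ for the positive lift of $w\in W$. For $T\subseteq S$, let $W_T$ and $A_T$ be the standard parabolic subgroups, $\Pi_T$ the simple roots, and $\Phi_T$ the root subsystem. Call $T$ *spherical* if $W_T$ is finite. Then $w_T$ is its longest element and $\Delta_T=\sigma_{w_T}$.

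Let $s\in S\setminus K$, and suppose that the component $Z$ of $K\cup\{s\}$ containing $s$ is spherical. The *atom*
$$\nu(K,s)=\Delta_{Z\setminus\{s\}}^{-1}\Delta_Z$$
satisfies $\nu^{-1}A_K\nu=A_{K'}$, where $K'=(K\cup\{s\})\setminus\{w_Zsw_Z\}$. We regard it as an arrow $K\to K'$. Let $\mathrm{Rib}(J,K)$ be the set of products of atoms and their inverses along paths from $J$ to $K$. Every $\rho\in\mathrm{Rib}(J,K)$ satisfies $\bar\rho\,\Pi_K=\Pi_J$.

Our starting point is the following fact.

**Atomic factorisation.** *If $z\in W$ and $z\Pi_{K'}=\Pi_K$, then $\sigma_z$ is a product of atoms along a path from $K$ to $K'$.*

For spherical $K$, this is the theorem of Elias, Ko, Libedinsky and Patimo [EKLP] that core double cosets have reduced atomic expressions. For arbitrary $K$, in the language of roots, see [Deo, Prop. 5.5] and [BH].

### Results

**Theorem A (ribbon conjecture).** *Let $J,Y\subseteq S$ and $g\in A$. Then $g^{-1}A_Jg\subseteq A_Y$ if and only if $g\in\mathrm{Rib}(J,K)A_Y$ for some $K\subseteq Y$. In particular, $g^{-1}A_Jg=A_Y$ if and only if $g\in \mathrm{Rib}(J,Y)A_Y$, and $N_A(A_J)=\mathrm{Rib}(J,J)A_J$.*

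Let $\Theta_J$ be the fixed space of $W_J$ in the contragredient representation. Let $\Omega_J$ be the interior, in $\Theta_J$, of its intersection with the Tits cone [IW]. The reflecting hyperplanes not containing $\Theta_J$ cut out a locally finite arrangement $\mathcal H^J$ in $\Omega_J$. Put
$$\mathcal X_J=(\Omega_J\times\Omega_J)\setminus\bigcup_{H\in\mathcal H^J}H\times H.$$
Put also $N(W,J)=N_W(W_J)/W_J$ and $N(A,J)=N_A(A_J)/A_J$. The group $N(W,J)$ acts freely and properly on $\mathcal X_J$ [GHLY].

**Theorem B (conjecture of [GHLY]).** *For every $J\subseteq S$, the space $\mathcal X_J/N(W,J)$ is a $K(N(A,J),1)$ and has the homotopy type of a finite complex. The covering $\mathcal X_J$ corresponds to the kernel of $N(A,J)\to N(W,J)$.*

Let $D$ be the poset of cosets $gA_T$ with $T$ spherical, ordered by inclusion. We call $T$ the *type* of the coset. We identify posets with their order complexes, so $D$ is the Deligne complex of [CD]. Let $D(Y)$ consist of the cosets contained in $A_Y$.

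**Theorem C.** *For every $Y\subseteq S$ and every subgroup $G\le A_Y$, the inclusion $D(Y)^G\subseteq D^G$ is a homotopy equivalence. Consequently, for every $G\le A$, the fixed set $D^G$ is empty or contractible.*

### Previous results

- Theorem A was conjectured by Godelle [G3]. It was known in spherical type [P1, G1], in FC type [G2], in dimension two [G3], and in affine types $\tilde A$ and $\tilde C$ [Ha]. Blufstein and Paris [BP] proved in general that a parabolic subgroup contained in $A_Y$ is parabolic in $A_Y$.
- Theorem B was proved for finite $W$ in [GHLY]. Goldman and Huang [GH] proved asphericity for a related class of affine arrangements.
- For $J=\emptyset$, Theorem B is the classical $K(\pi,1)$ conjecture, as is the contractibility of $D$. This was proved in spherical type by Deligne [Del], in affine type by Paolini and Salvetti [PS], and in general in a recent preprint of OpenAI [O1]. The companion preprint [O2] proves that intersections of parabolic subgroups are parabolic.

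To my knowledge, Theorems A–C are new in the stated generality.

### Method

From [O1, O2] I take the following strategy: act on an object attached to a framing vertex, compare its layers with their harmonic extensions, and show that descending links are empty or contractible. Proposition 4(a) and the case $G=1$ of Proposition 5(a) have counterparts in [O1].

The new ingredient is a convexity and folding argument on apartments, which also handles ties. It allows us to work with one layer at a time and equivariantly. The proofs of Theorems A–C use no result of [O1, O2].

We use the standard theory of Coxeter groups and spherical Artin monoids. We also use van der Lek's theorem [vdL] that $A_T$ is the Artin group of $W_T$ and that $A_T\cap A_U=A_{T\cap U}$. Finally we use Quillen's fibre lemma [Q]: a poset map $f:P\to Q$ is a homotopy equivalence if every $f^{-1}(Q_{\le q})$ is contractible.

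## 2. An action on complexes of modules

Fix $Y\subseteq S$. Let $\hat S=S\sqcup\{o\}$, with $m_{so}=2$ for $s\in Y$ and $m_{so}=3$ for $s\in S\setminus Y$. Put $b_{ss}=0$ and $b_{st}=2\cos(\pi/m_{st})$ for $s\ne t$. Inequalities between vectors are coordinatewise.

### Unfolding

We use a standard unfolding of the diagram; compare [HL]. Let $L=\prod_e\{1,\dots,m_e-1\}$, the product being over the pairs $e\subseteq\hat S$ with $3\le m_e<\infty$. Define a graph $\Gamma$ on $\hat S\times L$ as follows.

- If $3\le m_{st}<\infty$, join $(s,a)$ to $(t,a')$ when $a$ and $a'$ differ only in the coordinate $\{s,t\}$, and there by $1$.
- If $m_{st}=\infty$, join $(s,a)$ to $(t,a)$ by two edges.

Let $\Gamma_s$ be the set of vertices over $s$, and put $d(s,a)=\prod_e\sin(a_e\pi/m_e)/\sin(\pi/m_e)>0$. The sine addition formula gives
$$\sum_{i\in\Gamma_s,\ i\sim j}d(i)=b_{st}\,d(j)\qquad(j\in\Gamma_t),\tag{1}$$
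where edges are counted with multiplicity.

Lift $s\in S$ to the product of the commuting reflections $s_i$, $i\in\Gamma_s$, in the Coxeter group of $\Gamma$. By (1), the linear map $\alpha_i\mapsto d(i)\alpha_s$, for $i\in\Gamma_s$, intertwines the lifts with the original reflections. It also preserves the signs of roots. Hence reduced words lift to reduced words. The two sides of a braid relation for $s,t$ lift to the same element, since both make all simple roots over $\{s,t\}$ negative.

### Reflection functors

Add one more vertex to $\Gamma$, doubly joined to all the others. This makes the graph connected and non-Dynkin. Let $\Lambda$ be its completed preprojective algebra over $\mathbb C$. The modules we act on are finite-dimensional right $\Lambda$-modules that vanish at the added vertex.

Put $I_i=\Lambda(1-e_i)\Lambda$. We use the following facts from [BIRS, §III.1], [SY, §2] and [BKT, §5].

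1. For a reduced word $w=s_{i_1}\cdots s_{i_k}$, the ideal $I_w=I_{i_1}\cdots I_{i_k}$ depends only on $w$, and $I_w\cong I_{i_1}\otimes^L\cdots\otimes^LI_{i_k}$. The quotient $\Lambda/I_w$ is finite-dimensional and supported on $\{i_1,\dots,i_k\}$.
2. The ideal $I_w$ is tilting, of projective dimension at most one on both sides. Thus $-\otimes^LI_w$ is an autoequivalence of the derived category of complexes with finite-dimensional total cohomology. Its inverse is $\mathrm{RHom}(I_w,-)$.
3. The module $M\otimes I_i$ is obtained from $M$ by replacing $M_i$ with the cokernel of $M_i\to\bigoplus_{j\sim i}M_j$. The kernel of this map is $(\operatorname{soc}M)_i$.
4. For finite-dimensional modules, $\mathrm{Ext}^k(M,N)\cong\mathrm{Ext}^{2-k}(N,M)^*$.

For $w\in W$, write $I_w$ for the ideal of its lift. For $s\in S$, the ideal $I_s$ is idempotent, and $\Lambda/I_s$ is the sum of the simple modules over $s$. Dimension shifting and fact 4 give
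$$\mathrm{Tor}_1(M,I_w)\cong\mathrm{Hom}((\Lambda/I_w)^*,M),\qquad \mathrm{Ext}^1(I_w,M)\cong\mathrm{Hom}(M,\Lambda/I_w)^*.\tag{2}$$

The rule $X\cdot\sigma_s=X\otimes^LI_s$ defines a right action of $A$ on isomorphism classes of complexes. The generator $\sigma_s$ changes the dimensions of cohomology only at vertices over $s$.

For $p=\sigma_{s_1}\cdots\sigma_{s_k}\in A^+$, put $M\otimes p=M\otimes I_{s_1}\otimes\cdots\otimes I_{s_k}$. This is right exact in $M$. Define $x(M)\in\mathbb R^{\hat S}$ by
$$x_s(M)=\sum_{i\in\Gamma_s}d(i)\dim M_i.$$

**Lemma 1.** *Let $s\in S$ and $p\in A^+$, and let $T$ be spherical.*

(a) $x_s(M)+x_s(M\otimes\sigma_s)=\sum_{t\in\hat S}b_{st}x_t(M)+x_s(\operatorname{soc}M)$.

(b) $x(M\otimes\sigma_s^2p)\ge x(M\otimes\sigma_sp)$.

(c) *If $M$ is supported over $T$, then $M\otimes\Delta_T=0$.*

*Proof.* Part (a) follows from fact 3 and (1).

Since $I_s^2=I_s$, the map $M\otimes I_s\otimes I_s\to M\otimes I_s$ is onto. Right exactness gives (b).

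For (c), right exactness reduces us to a simple module over some $t\in T$. This module is killed by $-\otimes I_t$, and $\Delta_T\in\sigma_tA^+$. ∎

Let $X$ be the simple module at the vertex $(o,(1,\dots,1))$, placed in degree $0$, and put $X_g=X\cdot g$. Then $X_a\cong X$ for $a\in A_Y$.

Fix an integer $n\ge0$. Call $g$ *admissible* if $H^k(X_g)=0$ for all $k>n$. Put $M_g=H^n(X_g)$ and $x(g)=x(M_g)$. We record three properties.

- Admissibility and $x$ are invariant under left multiplication by $A_Y$.
- For $t\notin U$, the number $x_t(g)$ depends only on the coset $u=gA_U$. We denote it by $x_t(u)$.
- If $g$ is admissible and $p\in A^+$, then $gp$ is admissible and $M_{gp}\cong M_g\otimes p$.

**Lemma 2.** *Let $T$ be spherical, and let $g_1,g_2$ be admissible elements of the same coset of $A_T$. Then $g_1,g_2\in g_0A_T^+$ for some admissible $g_0$.*

*Proof.* Let $g$ be admissible. By fact 2 and (2), $g\sigma_w^{-1}$ is admissible if and only if $\mathrm{Hom}(M_g,\Lambda/I_w)=0$.

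Suppose $g\sigma_s^{-1}$ and $g\sigma_t^{-1}$ are admissible, with $s,t\in T$. Then $M_g$ has no simple quotient over $s$ or $t$. It therefore has no nonzero quotient supported over $\{s,t\}$, and so $g\Delta_{\{s,t\}}^{-1}$ is admissible.

Now choose $g=g_1p_1=g_2p_2$ with $p_i\in A_T^+$, and choose a common left multiple $q\in A_T^+$ of $p_1$ and $p_2$. Let $\mathcal P$ be the finite set of right divisors $p$ of $q$ for which $gp^{-1}$ is admissible. It contains $p_1$ and $p_2$, and it is closed under taking right divisors.

If $\sigma_sp,\sigma_tp\in\mathcal P$, then $\Delta_{\{s,t\}}p\in\mathcal P$ by the observation above. By the diamond lemma, $\mathcal P$ has a greatest element $p_0$. Take $g_0=gp_0^{-1}$. ∎

## 3. Convexity in a spherical coset

For $y\in\mathbb R^{\hat S}$ and $s\in S$, put
$$\lambda_s(y)=\sum_{t\in\hat S}b_{st}y_t-2y_s.$$
Call $y$ *subharmonic* on $R\subseteq S$ if $\lambda_s(y)\ge0$ for all $s\in R$. Call it *harmonic* on $R$ if equality holds for all $s\in R$.

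A subset $T$ is spherical exactly when the matrix $(2\delta_{st}-b_{st})_{s,t\in T}$ is positive definite. Its inverse is then entrywise nonnegative. So there is a unique vector $h_T(y)$ that is harmonic on $T$ and agrees with $y$ outside $T$. We also have the *maximum principle*: if $y'$ is subharmonic on $T$ and $y'\le y$ outside $T$, then $y'\le h_T(y)$.

Fix a spherical $T$. Give $V=\mathbb R^T\subset\mathbb R^{\hat S}$ the inner product defined by this matrix. The standard basis vectors are the simple roots $\alpha_t$, and we let $\omega_t$ be the dual basis. For $\eta\in V$ and $s,t\in T$,
$$(\omega_t,\eta)=\eta_t,\qquad(\alpha_t,\eta)=-\lambda_t(\eta),\qquad\omega_s+s\omega_s=\sum_{r\in T}b_{sr}\omega_r.$$

Given a module $M$, put $h=h_T(x(M))$. Let $F_M:V\to\mathbb R$ be linear on each Weyl chamber, with
$$F_M(w\omega_t)=x_t(M\otimes\sigma_w)-h_t\qquad(w\in W_T,\ t\in T).$$
This is well defined because the right side depends only on $t$ and $wW_{T\setminus\{t\}}$.

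**Lemma 3.** *The function $F_M$ is convex. If $F_M\ge0$ and $F_M(\alpha_s)=F_M(-\alpha_s)=0$, then $F_M(\omega_s)=0$.*

*Proof.* For $ws>w$, Lemma 1(a) and $\lambda_s(h)=0$ give
$$F_M(w\omega_s)+F_M(ws\omega_s)-\sum_{t\in T}b_{st}F_M(w\omega_t)=x_s(\operatorname{soc}(M\otimes\sigma_w))\ge0.\tag{3}$$
Thus $F_M$ is convex across every wall, and hence convex.

Now assume the hypotheses of the second claim, and put $y=x(M)-h\in V$. Let $N\subseteq M$ be a submodule supported over $T$. Right exactness and convexity give
$$F_M\ge F_{M/N}\ge(\,\cdot\,,y-x(N)).$$
Evaluating at $\pm\alpha_s$ gives $(\alpha_s,y-x(N))=0$. This includes the case $N=0$, so $(\alpha_s,x(N))=0$ for every such $N$.

Let $N$ be the largest such submodule. Applying the last equality along a composition series of $N$ shows that no composition factor lies over $s$. Hence $x_s(N)=0$.

By (2), $\mathrm{Tor}_1(M/N,I_w)=0$ for all $w\in W_T$. Hence $\mathrm{Tor}_1((M/N)\otimes\sigma_w,I_t)=0$ whenever $wt>w$ in $W_T$. By (2) again, the right side of (3) always vanishes for $M/N$. So $F_{M/N}=(\,\cdot\,,y-x(N))$.

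By Lemma 1(c), $M\otimes\Delta_T\cong(M/N)\otimes\Delta_T$. Thus $F_M=F_{M/N}$ on the antidominant chamber. It follows that $F_M(-\omega_s)=-y_s=-F_M(\omega_s)$. Since $F_M\ge0$, both values are zero. ∎

Call a coset in $D$ *admissible* if it contains an admissible element. For an admissible coset $v=gA_T$, put $h(v)=h_T(x(g))$. This does not depend on $g\in v$.

- The coset $v$ is *stable* if $x(g)\ge h(v)$ for all admissible $g\in v$.
- A *strict minimum* of $v$ is a stable coset $u\subsetneq v$, of type $U$, such that $\lambda_t(h(u))>0$ for all $t\in T\setminus U$.

**Proposition 4.** *Let $v$ be an admissible coset.*

(a) *The coset $v$ has at most one strict minimum.*

(b) *If $u\subseteq v$ is admissible and $h(u)=h(v)$, then $u$ is stable if and only if $v$ is stable.*

*Proof.* Let $T$ be the type of $v$. For admissible $g\in v$, write $F_g=F_{M_g}$ and define the *apartment*
$$\Sigma(g)=\{g\sigma_wA_U:w\in W_T,\ U\subseteq T\}.$$
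We identify $g\sigma_wA_U$ with the face of the Coxeter fan spanned by the vectors $w\omega_t$, $t\in T\setminus U$.

*Supporting functions.* Let $u=g\sigma_wA_U$ be stable, and put $\eta=h(u)-h(v)\in V$. The vector $\eta$ is fixed by $W_U$. For $z\in W_U$, the element $g\sigma_{wz}$ is admissible and lies in $u$. Therefore
$$F_g(wz\omega_t)\ge\eta_t=(wz\omega_t,w\eta),$$
with equality for $t\notin U$.

So the convex function $F_g-(\,\cdot\,,w\eta)$ vanishes on the face $u$ and is nonnegative on all chambers containing that face. A local minimum of a convex function is global. Hence
$$F_g\ge(\,\cdot\,,w\eta)\ \text{ on }V,\quad\text{with equality on the face }u.\tag{4}$$

*Folding.* Suppose $g=g'\sigma_s$, with $g'$ admissible and $s\in T$. If $sw>w$, then $g\sigma_w=g'\sigma_{sw}$. Hence
$$\text{every face of }\Sigma(g)\text{ in the half-space }(\alpha_s,\cdot)\ge0\text{ belongs to }\Sigma(g').\tag{5}$$
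If $sw<w$, then $g\sigma_w=g'\sigma_s^2\sigma_{sw}$, so $x(g\sigma_w)\ge x(g\sigma_{sw})$ by Lemma 1(b). Hence
$$F_g(s\theta)\le F_g(\theta)\quad\text{whenever }(\alpha_s,\theta)\le0.\tag{6}$$

*Proof of (a).* Let $u=g\sigma_wA_U$ be a strict minimum. Then $\theta=-w\eta$ is nonzero and lies in the relative interior of the face $u$. By (4) and the Cauchy–Schwarz inequality, $\theta/|\theta|$ is the unique minimiser of $F_g$ on the unit sphere. So an apartment contains at most one strict minimum.

If $g=g'\sigma_s$ as above, uniqueness of the minimiser and (6) force $(\alpha_s,\theta)\ge0$. By (5), $u\in\Sigma(g')$. By iteration, $u\in\Sigma(g_0)$ whenever $g_0$ is admissible and $u$ meets $g_0A_T^+$.

By Lemma 2, any two strict minima therefore lie in a common apartment. So they are equal.

*Proof of (b).* Stability of $v$ clearly implies stability of $u$. We prove the converse by induction on $|T|$. Call $u$ *flat* if $u\subsetneq v$, $u$ is stable, and $h(u)=h(v)$.

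**Claim.** If $g=g'\sigma_s$ as above and $\Sigma(g)$ contains a flat coset, then so does $\Sigma(g')$.

By (4), $F_g\ge0$. Its zero set $Z$ is therefore a convex cone and a union of faces. For $\theta\ne0$, let $u_\theta\in\Sigma(g)$ be the face containing $\theta$ in its relative interior. Then $\theta\in Z$ if and only if $h(u_\theta)=h(v)$.

For $\theta'$ near $\theta$ we have $u_{\theta'}\subseteq u_\theta\subsetneq v$. By the induction hypothesis, flatness of $u_\theta$ is thus locally constant on $Z\setminus\{0\}$.

Let $u_\theta$ be flat. By (5), it suffices to find a flat face in the half-space $(\alpha_s,\cdot)\ge0$. So assume $(\alpha_s,\theta)<0$. Then $s\theta\in Z$ by (6).

If $\theta\notin\mathbb R\alpha_s$, the segment $[\theta,s\theta]$ avoids $0$, and $u_{s\theta}$ is flat.

If $\theta\in\mathbb R\alpha_s$, Lemma 3 gives $\omega_s\in Z$. When the segment $[\theta,\omega_s]$ avoids $0$, the face $u_{\omega_s}$ is flat.

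In the remaining case $\omega_s\in\mathbb R\alpha_s$, so $s$ commutes with $U=T\setminus\{s\}$. Then $u_\theta=g\sigma_sA_U$ and $u_{\omega_s}=gA_U$. For admissible $g_1\in gA_U$, the element $g_1\sigma_s$ is admissible, lies in $u_\theta$, and has the same coordinates $x_t$ for $t\in U$. Hence $u_{\omega_s}$ is flat here too. This proves the claim.

Now suppose that $v$ contains a flat coset, and let $g_1\in v$ be admissible. By Lemma 2 and the claim, $g_1=g_0p$, where $g_0$ is admissible, $p\in A_T^+$, and $\Sigma(g_0)$ contains a flat coset. Thus $F_{g_0}\ge0$.

By Tits' solution of the word problem, braid moves and replacements $\sigma_s^2\to\sigma_s$ turn $p$ into some $\sigma_w$ with $w\in W_T$. Lemma 1(b) gives $x(g_1)\ge x(g_0\sigma_w)\ge h(v)$. So $v$ is stable. ∎

## 4. Fixed sets

Let $R\subseteq S$ be arbitrary, and let $c$ be a coset of $A_R$. Let $P(c)$ be the poset of admissible cosets in $D$ that are contained in $c$.

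For $u\in P(c)$ of type $U$, consider the vectors $y$ that are subharmonic on $R$ and satisfy $y_t\le x_t(u)$ for all $t\notin U$. They form a closed set that contains $0$ and is closed under coordinatewise maximum. By the maximum principle it is bounded above by $h(u)$. So it has a largest element, which we call $\varphi(u)$. The map $\varphi$ is order-preserving.

Put
$$U'=U\cup\{t\in R\setminus U:\varphi_t(u)<x_t(u)\}.$$
By maximality, $\varphi(u)$ is harmonic on $U'$ and agrees with $x(u)$ outside $U'$.

The set $U'$ is spherical. Otherwise, Perron–Frobenius would give a nonzero vector $p\ge0$, supported on $U'$ and subharmonic on $S$. Then $\varphi(u)+\varepsilon p$ would contradict maximality for small $\varepsilon>0$.

Let $u^+$ be the coset of type $U'$ containing $u$. Then $h(u^+)=\varphi(u^+)=\varphi(u)$. If $u_1\subseteq u_2$ and $\varphi(u_1)=\varphi(u_2)$, then $u_1^+\subseteq u_2^+$.

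Call $v\in P(c)$ *critical* if $h(v)$ is subharmonic on $R$. This is equivalent to $v^+=v$. Let $\mathrm{Sink}(c)$ be the poset of stable critical cosets.

For any admissible $v$ of type $T$, define
$$L(v)=\{u\subseteq v\text{ admissible}: x_t(u)<h_t(v)\text{ for some }t\in T\text{ outside the type of }u\}.$$
This poset does not depend on $c$, and it is empty exactly when $v$ is stable. For critical $v$, the definition of $\varphi$ gives
$$L(v)=\{u\in P(c):u\subseteq v,\ \varphi(u)\ne\varphi(v)\}.\tag{7}$$
In particular, $\varphi$ is constant on each component of $\mathrm{Sink}(c)$.

**Proposition 5.** *Let $G\le A_Y$.*

(a) *If $v$ is admissible, unstable and fixed by $G$, then $L(v)^G$ is contractible.*

(b) *The inclusion $\mathrm{Sink}(c)^G\subseteq P(c)^G$ is a homotopy equivalence.*

*Proof.* Define the *height* of $u$ to be $\sum_t\varphi_t(u)$. It is a linear combination of the integers $\dim(M_g)_i$, with nonnegative coefficients depending only on the type of $u^+$. So only finitely many heights lie below any given bound. List them as $r_1<r_2<\cdots$.

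Let $r\le\infty$, and let $Q\subseteq P(c)^G$ consist of the elements of height less than $r$. We first prove:

$(*)$ *If $L(v)^G$ is contractible for every unstable critical $v\in Q$, then the inclusion $Q\cap\mathrm{Sink}(c)\subseteq Q$ is a homotopy equivalence.*

Put $Q_0=Q\cap\mathrm{Sink}(c)$. Let $Q_k$ be the union of $Q_0$ and the elements of $Q$ of height at most $r_k$. Let $Q_k'$ be the union of $Q_{k-1}$ and the critical elements of $Q$ of height $r_k$.

Define a map $Q_k\to Q_k'$ by $u\mapsto u^+$ at height $r_k$, and by the identity elsewhere. By (7), a sink contains no coset of smaller height, so this map is order-preserving. It is a retraction and satisfies $u\subseteq u^+$. Hence the inclusion $Q_k'\subseteq Q_k$ is a homotopy equivalence.

An element $v\in Q'_k\setminus Q_{k-1}$ is critical and unstable. By Proposition 4(b), it contains no sink of its own height. By (7),
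$$\{u\in Q_{k-1}:u\subseteq v\}=L(v)^G.$$
Quillen's lemma shows that $Q_{k-1}\subseteq Q'_k$ is a homotopy equivalence. Taking the union over $k$ proves $(*)$.

We prove (a), for all $G$ at once, by induction on the size of the type $T$ of $v$. Take $c=v$ and $R=T$. By (7), $L(v)$ consists of the elements of height less than that of $v$, and these have smaller type. By induction and $(*)$,
$$L(v)^G\simeq E^G,\qquad\text{where } E=L(v)\cap\mathrm{Sink}(v).$$
The case $G=1$ shows that $E$ is nonempty.

For $u\in E$, let $Z=\{t\in T:\lambda_t(h(u))=0\}$. This is a proper subset of $T$, because $h(u)\ne h(v)$. The coset of type $Z$ containing $u$ has the same vector $h$, so it is stable by Proposition 4(b). It is therefore a strict minimum of $v$, and it belongs to $E$.

By Proposition 4(a), this coset does not depend on $u$. So $E$ has a greatest element, which is necessarily fixed by $G$. Hence $E^G$ is contractible, proving (a).

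Part (b) is now $(*)$ with $r=\infty$. ∎

**Proof of Theorem C.** We now let $n$ vary. Write $D_n=P(A)$ and $\mathrm{Sink}_n=\mathrm{Sink}(A)$ for the posets defined at level $n$. Then $D_0\subseteq D_1\subseteq\cdots$, and their union is $D$.

Let $n\ge1$ and $v\in D_n$. We claim that $h(v)=0$ if and only if $v\in D_{n-1}$. The "if" direction is clear. Conversely, suppose $h(v)=0$, and write $v=gA_T$ with $g$ admissible. Then $M_g$ is supported over $T$, so $M_{g\Delta_T}=0$ by Lemma 1(c). This proves the claim.

Every coset with $h(v)=0$ is a sink. Hence $D_{n-1}$ is a union of components of $\mathrm{Sink}_n$. By Proposition 5(b), the map $\pi_0(D_{n-1})\to\pi_0(D_n)$ is injective.

The complex $D$ is connected, because the $\sigma_s$ generate $A$. Also $D_0\neq\emptyset$. Therefore every $D_n$ is connected, and so is every $\mathrm{Sink}_n$. Consequently
$$\mathrm{Sink}_n=D_{n-1}\qquad(n\ge1).\tag{8}$$

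Now take $n=0$. For $a\in A_Y$, the vector $x(a)$ is the unit vector $\epsilon_o$. This vector is subharmonic on $S$ and harmonic exactly on $Y$. Thus $D(Y)\subseteq\mathrm{Sink}_0$.

Since $\mathrm{Sink}_0$ is connected, all its elements have $h=\epsilon_o$, so their types lie in $Y$. By connectedness again, they all lie in one coset of $A_Y$. Hence
$$\mathrm{Sink}_0=D(Y).\tag{9}$$

By (8), (9) and Proposition 5(b), all the inclusions
$$D(Y)^G\subseteq D_0^G\subseteq D_1^G\subseteq\cdots$$
are homotopy equivalences. Their union is $D^G$, which proves the first assertion.

Finally, if $G\le A$ and $D^G\ne\emptyset$, conjugate $G$ into some $A_Y$ with $Y$ spherical. Then $D(Y)^G$ has the greatest element $A_Y$, so it is contractible. ∎

**Lemma 6.** *Let $R\subseteq S$. If all the cohomology of $X_g$ vanishes over $S\setminus R$, then $g\in A_YA_R$.*

*Proof.* Let $c=gA_R$, and choose the least $n\ge0$ for which $P(c)\ne\emptyset$. By Proposition 5(b), there is some $v\in\mathrm{Sink}(c)$.

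The vector $h(v)$ is nonnegative and vanishes on $S\setminus R$, so it is subharmonic on all of $S$. Thus $v\in\mathrm{Sink}_n$. By (8) and minimality, $n=0$. By (9), $v\subseteq A_Y$. So $gA_R$ meets $A_Y$. ∎

## 5. Proof of Theorem A

We use Theorem A for finite $W$, which is due to Paris and Godelle [P1, G1].

**Lemma 7.** *Let $J$ be spherical. Then $\mathcal F=D^{A_J}$ is contractible. It consists of the cosets $\rho A_T\in D$ with $\rho\in\mathrm{Rib}(J,K)$ and $K\subseteq T$.*

*Proof.* Contractibility follows from Theorem C. The listed cosets form a nonempty, upward closed subset of $\mathcal F$.

This subset is also downward closed in $\mathcal F$. Indeed, suppose $\rho aA_U\in\mathcal F$, with $a\in A_T$ and $U\subseteq T$. Then $a^{-1}A_Ka\subseteq A_U$. The finite case gives $a\in\mathrm{Rib}(K,K')A_U$ for some $K'\subseteq U$.

Since $\mathcal F$ is connected, the subset is all of $\mathcal F$. ∎

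The "if" direction of Theorem A is clear. So suppose that $G=g^{-1}A_Jg\subseteq A_Y$.

**Spherical $J$.** The poset $D^G=g^{-1}\mathcal F$ is nonempty. By Theorem C, so is $D(Y)^G$. Hence some coset $\rho A_T$ from Lemma 7 is contained in $gA_Y$. This gives $K\subseteq T\subseteq Y$ and $g\in\rho A_Y$.

**General $J$.** Write $J=J_\infty\sqcup J_f$, where $J_\infty$ is the union of the nonspherical components. Put
$$R=\{t\in S\setminus J_\infty:m_{st}=2\text{ for all }s\in J_\infty\},\tag{10}$$
so that $J_f\subseteq R$.

Let $X'=X_{g^{-1}}$ and $\xi=\sum_kx(H^k(X'))$. For $s\in J$ we have $X'\cdot\sigma_s\cong X'$, because $g^{-1}\sigma_sg\in A_Y$. Since $I_s$ has projective dimension at most one, $H^k(X')\otimes I_s$ embeds in $H^k(X'\cdot\sigma_s)$. Summing Lemma 1(a) over $k$ therefore gives $\lambda_s(\xi)\le0$ for all $s\in J$.

Let $Z$ be a component of $J_\infty$. By Perron–Frobenius, there is a vector $p$, supported on $Z$, that is strictly positive and subharmonic on $Z$. Then
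$$0\ge\sum_{s\in Z}p_s\lambda_s(\xi)=\sum_{s\in Z}\xi_s\lambda_s(p)+\sum_{s\in Z,\ t\in\hat S\setminus Z}p_sb_{st}\xi_t.$$
Every term on the right is nonnegative. Hence $\xi_t=0$ for every neighbour $t\notin Z$ of $Z$. As $\xi_o=1$, the vertex $o$ is not a neighbour of $Z$. This means $Z\subseteq Y$.

Simple modules at distinct nonadjacent vertices have no extensions in any degree. So $X'$ is the direct sum of a complex with cohomology over $Z$ and a complex with no cohomology over $Z$. The second summand is nonzero, and $X'$ is indecomposable because $X$ is. Hence $\xi$ also vanishes on $Z$.

We have shown that $J_\infty\subseteq Y$ and that $\xi$ vanishes on $S\setminus R$. By Lemma 6, $g=g_1a$ with $g_1\in A_R$ and $a\in A_Y$. Then
$$g_1^{-1}A_{J_f}g_1\subseteq A_Y\cap A_R=A_{Y\cap R}.$$
Apply the case of spherical $J$ inside $A_R$. It gives $g_1\in\rho A_{Y\cap R}$, where $\rho$ is a ribbon of $A_R$ from $J_f$ to some $K_f\subseteq Y\cap R$.

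Adjoining $J_\infty$ to every subset along the path does not change the atoms. So $\rho\in\mathrm{Rib}(J,J_\infty\sqcup K_f)$ and $g\in\rho A_Y$. ∎

## 6. Proof of Theorem B

Let $C_T$ denote the open face of type $T$ of the fundamental chamber.

The *Salvetti poset* $\mathcal S$ of $(\Omega_J,\mathcal H^J)$ consists of the pairs $(C,\tau)$, where $C$ is a chamber and $\tau$ is a face of $C$ in $\Omega_J$. We have $(C',\tau')\le(C,\tau)$ if $\tau\subseteq\overline{\tau'}$ and no hyperplane containing $\tau'$ separates $C$ from $C'$.

Salvetti's theorem gives $\mathcal S\simeq\mathcal X_J$ ([Sa]; see [P2, §3] for arrangements in open convex cones). The equivalence comes from the nerve of a cover that can be chosen $N(W,J)$-invariant. It therefore induces
$$\mathcal S/N(W,J)\simeq\mathcal X_J/N(W,J).$$

### Step 1: the faces, and reduction to spherical $J$

Let $wC_T\subseteq\Theta_J$, with $w$ minimal in $wW_T=W_JwW_T$. By Kilmoyer's theorem on minimal double coset representatives, $w\Pi_K=\Pi_J$ for some $K\subseteq T$. We claim that $wC_T\subseteq\Omega_J$ if and only if every nonspherical component of $T$ lies in $K$.

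After translating by $w^{-1}$, we may work in $\Theta_K$. Let $\theta\in C_T$ and $\theta'\in C_K$. If $\theta\in\Omega_K$, then $\theta-\varepsilon\theta'$ lies in the Tits cone for small $\varepsilon>0$. It is negative on $\Phi_T^+\setminus\Phi_K$, so this set is finite. But an infinite irreducible root system has infinitely many roots outside each proper parabolic subsystem [Deo, Prop. 4.2]. This proves one direction.

Conversely, suppose that the nonspherical components of $T$ lie in $K$. Then every point of $\Theta_K$ near $\theta$ is moved into the closed fundamental chamber by an element of the finite group generated by the spherical components of $T$. So $\theta\in\Omega_K$.

Let $R$ be as in (10). Every atom occurring in a path that starts at $J$ lies in $A_R$. By atomic factorisation, the faces of $\Omega_J$ are therefore the sets $wC_{J_\infty\sqcup T'}$, where $w\in W_R$, the set $T'\subseteq R$ is spherical, and $W_{J_f}\subseteq wW_{T'}w^{-1}$. The hyperplanes of $\mathcal H^J$ through such a face come from roots in $w\Phi_{T'}$.

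Hence $(W,J)$ and $(W_R,J_f)$ have the same Salvetti poset. Atomic factorisation and Theorem A also give
$$N(W,J)=N(W_R,J_f),\qquad N(A,J)=N(A_R,J_f).$$

So we may assume that $J$ is spherical. The faces are then the sets $wC_T\subseteq\Theta_J$ with $T$ spherical. The chambers are the sets $wC_K$ with $w\Pi_K=\Pi_J$, and each chamber determines this $w$.

### Step 2: lifting the Salvetti poset by atoms

The chambers adjacent to the face $wC_T$ of $wC_K$ are the sets $wzC_{K'}$, where $z\in W_T$ and $z\Pi_{K'}=\Pi_K$. Thus they are indexed by the core double cosets $W_KzW_{K'}$ in $W_T$.

For $K'\subseteq T'\subseteq T$, we have $(wzC_{K'},wzC_{T'})\le(wC_K,wC_T)$ exactly when the roots $z(\Phi^+_{T'}\setminus\Phi_{K'})$ are positive. Since $z\Phi_{K'}^+=\Phi_K^+$, this holds exactly when $z$ is minimal in $zW_{T'}$.

Let $\tilde{\mathcal S}$ be the set of pairs $(c,v)$ in $\mathcal F$ such that $c\subseteq v$ and the type of $c$ has size $|J|$. By Lemma 7, these are the pairs $(\rho A_K,\rho A_T)$ with $\rho\in\mathrm{Rib}(J,K)$ and $K\subseteq T$ spherical.

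For pairs of types $(K',T')$ and $(K,T)$, declare $(c',v')\le(c,v)$ if $v'\subseteq v$ and $c'=c\sigma_z$ for some $z\in W_T$ such that
$$z\Pi_{K'}=\Pi_K\quad\text{and}\quad z\text{ is minimal in }zW_{T'}.$$
This is a partial order, since $\sigma_z\sigma_{z'}=\sigma_{zz'}$ for such $z$ and all $z'\in W_{T'}$. The map
$$\pi:\tilde{\mathcal S}\to\mathcal S,\qquad(\rho A_K,\rho A_T)\mapsto(\bar\rho C_K,\bar\rho C_T)$$
is order-preserving.

An order relation in $\mathcal S$ determines its element $z$. By atomic factorisation, $\sigma_z\in\mathrm{Rib}(K,K')$. Given a lift of either end, the relation therefore lifts uniquely, by $c'=c\sigma_z$ or by $c=c'\sigma_z^{-1}$. So $\pi$ is a covering of order complexes.

The group $N(A,J)$ acts on $\tilde{\mathcal S}$ by left multiplication, and $\pi$ is equivariant for $N(A,J)\to N(W,J)$. The action is free because $\rho A_K=A_J\rho$.

In both posets, two elements lie in the same orbit exactly when they have the same pair of types $(K,T)$. The induced covering
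$$\tilde{\mathcal S}/N(A,J)\longrightarrow\mathcal S/N(W,J)$$
of the connected base is thus injective on vertices. It is therefore a homeomorphism. These quotients are finite complexes, since there are finitely many pairs of types and each element has finitely many elements below it.

It remains to prove that $\tilde{\mathcal S}$ is contractible.

### Step 3: contractibility

Suppose first that $W$ is finite. The theorem of [GHLY] says that sending each positive wall crossing to the corresponding atom induces an isomorphism
$$\pi_1(\mathcal X_J/N(W,J))\cong N(A,J).$$
The positive edges of our covering lead from $c$ to $c\,\nu(K,s)$. So this isomorphism is its monodromy, and $\tilde{\mathcal S}$ is the universal cover. Restrictions of finite Coxeter arrangements are simplicial. Hence $\tilde{\mathcal S}$ is contractible by Deligne's theorem [Del].

For general $W$, consider the order-preserving map
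$$q:\tilde{\mathcal S}\to\mathcal F,\qquad(c,v)\mapsto v.$$
Let $v=\rho A_T$ be as in Lemma 7. Translation by $\rho^{-1}$ identifies $q^{-1}(\mathcal F_{\subseteq v})$ with the poset $\tilde{\mathcal S}$ of the pair $(W_T,K)$. That poset is contractible by the finite case.

Quillen's lemma gives $\tilde{\mathcal S}\simeq\mathcal F$, and $\mathcal F$ is contractible by Lemma 7. The assertion about the covering $\mathcal X_J$ follows from the equivariance of $\pi$. ∎

## 7. Consequences

**Corollary 8.** *The restriction of an affine Coxeter arrangement to any of its flats has aspherical complexified complement.*

*Proof.* By taking products, we may assume that $W$ is irreducible. Up to the action of $W$, the open cone over the flat is $\Omega_J$ for a spherical $J$. The restricted affine arrangement has the same Salvetti poset as $\mathcal H^J$. Apply Theorem B. ∎

This covers the restrictions in types $\tilde E_6$, $\tilde E_7$ and $\tilde E_8$, and all the affine intersection arrangements attached to threefold flops in [IW, HW].

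The last corollary uses the theorem of [O2] that every element of $A$ lies in a unique smallest parabolic subgroup.

**Corollary 9.** *In every Artin group of finite rank:*

(a) *if $P$ is parabolic and $g^k\in P$ for some $k\ge1$, then $g\in P$;*

(b) *there is an algorithm that decides whether a given parabolic subgroup is conjugacy stable.*

*Proof.* (a) Let $Q\subseteq P$ be the smallest parabolic subgroup containing $g^k$. Then $g$ normalises $Q$. By Theorem B, the group $N_A(Q)/Q$ has a finite classifying space, so it is torsion-free. Hence $g\in Q$.

(b) Cumplido [Cu, Theorem A] gives such an algorithm under three hypotheses: standardisability, the ribbon property, and the existence of smallest parabolic subgroups. Theorem A above supplies the first two, and [O2] supplies the third. ∎
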